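# The minimal complexes of colored rational tangles

Claude

*Autonomous unpublished manuscript*

**Abstract.** Wang found explicit minimal complexes for colored braids on two strands. We extend his theorem to all rational tangles, with any colors and orientations, over the integers. Every component of the differential is a single word in divided differences and elementary foams, read off from a meander. By closing these complexes, we compute the colored $\mathfrak{sl}_N$ homology of every two-bridge link and identify it with the cohomology of a space of $\mathrm{SU}(N)$ representations. We also show that the colored HOMFLY homology of a two-bridge knot grows exactly exponentially.

## 1. Introduction

When both strands are colored by $1$, the $\mathfrak{sl}_N$ complex of a rational tangle retracts onto a zigzag. For slope $2/5$, with grading shifts omitted, it is

$$W_0\xleftarrow{\ h\ }W_0\xleftarrow{\ v\ }W_1\xrightarrow{\ f\ }W_1\xrightarrow{\ v\ }W_0\xrightarrow{\ h\ }W_0\xrightarrow{\ g\ }W_0 .$$

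Here $W_0,W_1$ are the two basic webs, $v$ is the simplest foam between them, and $f,g,h$ are polynomials in dots. Such descriptions are due to Thompson [Tho] and Kotelskiy–Watson–Zibrowius [KWZ] for $N=2$, and to Higgins [Hig] for general $N$. These complexes are *minimal*: all their self homotopy equivalences are isomorphisms.

For higher colors, Wedrich [We1] determined the chain objects by a recursion but left the differential uncomputed. Hogancamp–Rose–Wedrich [HRW] found it for the full twist, and Wang [Wa1] for every braid on two strands, that is, for the integer tangles. We construct a complex $\mathscr C(m,n)$ that settles every slope $m/n$.

**Theorem 1.1.** *Let $\tau$ be an oriented rational tangle whose strands have colors $0<k_1,k_2<N$, and let $b=\min(k_1,k_2,N-k_1,N-k_2)$. Let its slope be $\pm m/n$ in the coordinates of section 4.4.*

1. *Up to an overall shift, the integral $\mathrm U(N)$-equivariant complex of $\tau$ is homotopy equivalent to $\mathscr C(m,n)$ or to its dual, according to the sign.*
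2. *$\mathscr C(m,n)$ is minimal. It contains $m^rn^{b-r}$ shifted copies of the indecomposable web $W_r$, for $0\le r\le b$.*
3. *$\mathscr C(k,1)$ is defined over singular Soergel bimodules, where it is isomorphic to a shift of Wang's complex $\mathscr F^k(\mathscr P)$.*

For a colored link $L$, let $\mathscr R_N(L)$ be the space of homomorphisms $\pi_1(S^3\setminus L)\to\mathrm{SU}(N)$ that send each meridian of color $k$ to a conjugate of $e^{k\pi i/N}(-\mathrm{Id}_k\oplus\mathrm{Id}_{N-k})$.

**Theorem 1.2.** *Let $L$ be a two-bridge knot or link of determinant $n\geq1$, with colors strictly between $0$ and $N$.*

1. *The colored $\mathfrak{sl}_N$ homology of $L$ is isomorphic to $H^*(\mathscr R_N(L);\mathbf Z)$ as an abelian group. Its equivariant version is isomorphic to $H^*_{\mathrm U(N)}(\mathscr R_N(L);\mathbf Z)$ as an $H^*(\mathrm{BU}(N))$-module.*
2. *If $L$ is a knot of color $k$, its reduced homology is free of rank $n^{\min(k,N-k)}$.*
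3. *If $L$ is a knot, the Poincaré polynomials $P_b(a,q,t)$ of its reduced $\Lambda^b$-colored HOMFLY homologies satisfy $P_b(a,1,t)=P_1(a,1,t)^b$, up to a monomial. The total dimension is $n^b$.*

Theorem 5.1 gives the gradings up to an overall shift.

*Remark 1.3.* The comparison in part 1 originates with Kronheimer–Mrowka [KM] and Jacobsson–Rubinsztein [JR] for $N=2$. Wang proposed the colored version and proved it for the Hopf link and the trefoil [Wa2]. He later computed the colored homology of $T(2,2k+1)$ [Wa3], and Xu [Xu] treated the colored HOMFLY homology of these knots. Rasmussen [Ras] computed the reduced homology of two-bridge knots in color $1$. Part 3 is the exponential growth property of Gorsky–Gukov–Stošić [GGS]; we do not address their fourth grading. Wedrich [We2] proved the lower bound on the dimension for all knots, and Stošić–Wedrich [SW] found quiver formulas for the Euler characteristics of two-bridge links.

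*Remark 1.4.* Following Wedrich [We1], we index the objects by configurations of $b$ particles on the intersections of an arc with two vertical lines. The differential becomes simple once the variables are ordered by position on the lines, rather than along the arc as in [Wa1]. A particle then moves along the arc and contributes a divided difference for each particle it passes. This rule is modeled on the strand algebras of bordered Floer theory [LOT, MR]. The elementary foams, and the strategy of filtering a complex and then untwisting it, come from [Wa1].

Section 2 collects identities and background. Section 3 constructs $\mathscr C$, section 4 proves Theorem 1.1, and section 5 proves Theorem 1.2.

## 2. Preliminaries

### 2.1. Divided differences

Write $\mathrm{Sym}(X_1,\dots,X_k)$ for the integer polynomials that are symmetric in each alphabet $X_i$, and put $\chi_X(y)=\prod_{x\in X}(y-x)$. The ideal $(\chi_X\mid\varphi)$ is generated by the coefficients of the remainder of $\varphi$ modulo $\chi_X$. If $\varphi=\chi_Z$ for an independent alphabet with $|Z|\ge|X|$, these coefficients form a regular sequence in $\mathrm{Sym}(X,Z)$, with quotient $\mathrm{Sym}(X,Z-X)$.

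Let $s_i$ swap $x_i$ and $x_{i+1}$, and let $\partial_i=(x_i-x_{i+1})^{-1}(1-s_i)$. Set
$$\partial_{j\leftarrow i}=\partial_{j-1}\cdots\partial_i\quad(j\ge i),\qquad \partial_{j\leftarrow i}=\partial_j\cdots\partial_{i-1}\quad(j\le i),$$
and define $s_{j\leftarrow i}$ likewise. We picture a strand moving from slot $i$ to slot $j$. A word in the $\partial_i$ vanishes if two strands cross twice, and otherwise depends only on its permutation.

A *list* is a finite ordered set, whose elements we call vertices. A *state* $\lambda$ puts $\lambda_\alpha\ge0$ particles on each vertex $\alpha$. It cuts $x_1,\dots,x_{|\lambda|}$ into consecutive blocks of sizes $\lambda_\alpha$. Let $P(\lambda)$ be the ring of polynomials symmetric in each block; any further variables are treated as scalars. Define
$$O^\pm_\alpha(y)\colon P(\lambda)\to P(\lambda-\alpha)[y],\qquad I^\pm_\alpha(y)\colon P(\lambda)[y]\to P(\lambda+\alpha)$$
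as follows, always renumbering the other variables in order.

- $O^+_\alpha(y)$ moves the last strand of block $\alpha$ to the last slot by divided differences, and names the last variable $y$.
- $O^-_\alpha(y)$ moves the first strand of block $\alpha$ to the first slot, and names the first variable $y$.
- $I^-_\alpha(y)$ puts $y$ in the first slot and moves that strand to the end of block $\alpha$.
- $I^+_\alpha(y)$ puts $y$ in the last slot and moves that strand to the start of block $\alpha$.

We set $O^\pm_\alpha=0$ when $\lambda_\alpha=0$. The braid relations and $\partial_i^2=0$ show that the values have the stated symmetry. Reversing the order of all variables exchanges the superscripts and negates each divided difference.

**Lemma 2.1.** *Let $\partial$ be the divided difference in $(y,y')$. For $\alpha<\beta$:*

1. *$O^+_\beta(y)O^+_\alpha(y')=\partial\,O^+_\alpha(y)O^+_\beta(y')$, and the values of $O^+_\alpha(y)O^+_\alpha(y')$ are symmetric in $y,y'$.*
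2. *$I^-_\beta(y)I^-_\alpha(y')=I^-_\alpha(y)I^-_\beta(y')\,\partial$, and $I^-_\alpha(y)I^-_\alpha(y')$ kills polynomials symmetric in $y,y'$.*
3. *$O^+_\beta(y)$ commutes with $I^-_\alpha(y')$.*

*For all $\alpha,\beta$:*

4. *$O^+_\alpha(y)$ commutes with $O^-_\beta(y')$, and $I^+_\alpha(y)$ commutes with $I^-_\beta(y')$.*
5. *$O^\pm_\alpha(y)I^\pm_\beta(y')=\pm I^\pm_\beta(y')\,\partial\,O^\pm_\alpha(y)$, unless $\alpha=\beta$ and $\lambda_\alpha=0$. In that case the left side is zero or the substitution $y'\mapsto y$.*

*Proof.* The two sides of each identity are reduced words for the same permutation. The two moving strands cross once in 1, 2 and 5, never in 3, and at most once in 4.

In $O^+_\alpha O^+_\alpha$, two strands of one block move in parallel, so their symmetry persists. In $I^-_\alpha I^-_\alpha$ the two strands cross, so the word can be rewritten to apply $\partial$ first. In the exceptional case of 5, one strand retraces its path. ∎

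For $\alpha<\beta$ and a polynomial $\varphi(y)$ with scalar coefficients, define
$$A^\varphi_{\alpha\to\beta}=I^+_\beta(y)\,\varphi(y)\,O^-_\alpha(y),\qquad B^\varphi_{\beta\to\alpha}=I^-_\alpha(y)\,\varphi(y)\,O^+_\beta(y).$$

**Lemma 2.2.** *Each $B^\varphi$ squares to zero, and $B^\varphi_{\beta\to\alpha}$ commutes with $B^\varphi_{\beta'\to\alpha'}$ if $\alpha<\alpha'<\beta'<\beta$. The same holds for the $A^\varphi$. Moreover, put $\varphi_y(y')=(\varphi(y')-\varphi(y))/(y-y')$. For any vertex $\eta$,*
$$O^+_\eta(y)A^\varphi=A^{\varphi_y}O^+_\eta(y)+\varphi(y)\,\Xi,\qquad A^\varphi I^-_\eta(y)=I^-_\eta(y)A^{\varphi_y}+\Xi'\varphi(y),\tag{1}$$
*where $\Xi,\Xi'$ lie in the nil-Hecke algebra of the variables involved.*

*Proof.* By parts 3, 2 and 1 of Lemma 2.1, both products of the two operators $B^\varphi$ equal
$$I^-_\alpha(y)I^-_{\alpha'}(y')\,\varphi(y)\varphi(y')\,\partial\,O^+_{\beta'}(y)O^+_\beta(y').$$
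The same parts give $(B^\varphi)^2=0$. Reversing the variables gives the claims for $A^\varphi$. Formula (1) follows from parts 5 and 4 and the Leibniz rules
$$\partial\,\varphi(y')=\varphi_y(y')+\varphi(y)\,\partial,\qquad \varphi(y')\,\partial=\varphi_y(y')+\partial\,\varphi(y).$$
In the exceptional case of part 5, only the error term of (1) is present. ∎

**Lemma 2.3.** *If $|\lambda|=\ell\geq1$, then $\sum_\alpha I^-_\alpha(y)\psi(y)O^+_\alpha(y)$ acts on $P(\lambda)$ as multiplication by the symmetric polynomial $\partial_{\ell\leftarrow1}(\psi(x_1))$.*

*Proof.* Let $M_k=\partial_{k\leftarrow1}\,\psi(x_1)\,s_{1\leftarrow\ell}\,\partial_{\ell\leftarrow k}$. It kills $P(\lambda)$ unless $k$ ends a block, so our operator is the restriction of $\sum_kM_k$. By the braid relations, $\partial_i$ commutes with $M_k$ for $k\ne i,i+1$. Also $\partial_iM_{i+1}=0=M_i\partial_i$ and $\partial_iM_i=M_{i+1}\partial_i$. Hence
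$$\Delta=\sum_kM_k-\sum_k\frac{\psi(x_k)}{\prod_{i\ne k}(x_k-x_i)}$$
commutes with every $\partial_i$. The second sum is $\partial_{\ell\leftarrow1}(\psi(x_1))$, so we must show $\Delta=0$.

Take $\psi$ generic and write $\Delta=\sum_k\psi(x_k)\Delta_k$, where the $\Delta_k$ are combinations of permutations with rational coefficients independent of $\psi$. In $\sum_kM_k$, the factor $\psi(x_\ell)$ arises only by choosing the transposition in every factor of $\partial_{\ell\leftarrow1}$ in $M_\ell$. This gives $\Delta_\ell=0$. If $\Delta_{k+1}=0$, the coefficient of $\psi(x_{k+1})$ in $[\partial_k,\Delta]$ is $-(x_k-x_{k+1})^{-1}s_k\Delta_k$. So $\Delta_k=0$ as well. ∎

### 2.2. Singular Bott–Samelson bimodules

Webs run from right to left, and we list endpoints from top to bottom. For $c_1,c_2\ge b$, let $\mathcal B(c_1,c_2)$ be the category of singular Bott–Samelson bimodules with right boundary $(c_1,c_2)$ and left boundary $(b,c_1+c_2-b)$. Call the right alphabets $\mathbf F,\mathbf G$, and put $f=\chi_{\mathbf F}$, $g=\chi_{\mathbf G}$ and $S=\mathrm{Sym}(\mathbf F,\mathbf G)$.

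For $0\le r\le b$, let $X=\{x_1,\dots,x_r\}$ and $Y=\{x_{r+1},\dots,x_b\}$. Up to shift, the webs $V_r$ and $W_r$ of [Wa1] have bimodules
$$V_r=S[x_1,\dots,x_b]\big/(\chi_Y\mid f,\ \ \chi_X\chi_Y\mid fg),\qquad W_r=V_r^{\mathfrak S_r\times\mathfrak S_{b-r}}.$$
Thus $V_r=\mathbf Z[x_1,\dots,x_b]\otimes_{\mathrm{Sym}(X,Y)}W_r$, and $\partial_i$ acts on $V_r$ for $i\neq r$.

A *point* of $V_r$ is an injection $X\sqcup Y\to\mathbf F\sqcup\mathbf G$ sending $Y$ into $\mathbf F$. The module $V_r$ is free over $S$, of rank equal to the number of points, and its elements are determined by their values at the points.

We use the bimodule maps induced by the following operators on polynomials:
$$v=1\colon V_r\to V_{r-1},\qquad z=g(x_r)\colon V_{r-1}\to V_r,\qquad u=s_{1\leftarrow r}\,z\,s_{r\leftarrow b}=g(x_1)\,s_{1\leftarrow b}.$$
All three have degree $c_2$. Up to sign, $v$ and $z$ are the foams $Z$ of [Wa1, §3.1].

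Let $T$ be the Rickard complex of a positive crossing, shifted to start in cohomological degree $0$. It is invertible up to homotopy. Tensoring with $T$ on the right lands in complexes over $\mathcal B(c_2,c_1)$. There we keep the names of the alphabets and write $V_r',W_r'$ for the modules above with $f$ and $g$ exchanged. In particular $V_b'=V_b$.

We use two results of [Wa1], found in Proposition 5.4, Remark 5.6, Lemma 5.7 and the case $k=1$ of Theorem 5.1. The second goes back to [HRW].

- **(B1)** Every object of $\mathcal B(c_1,c_2)$ is a sum of shifts of the $W_r$. The group $\mathrm{Hom}(W_r,W_{r'})$ starts in degree $|r-r'|(c_2-b+|r-r'|)$, where it is $\mathbf Z$. For $r'=r-1$ the generator is $\zeta=\partial_{b\leftarrow r}\,v$.
- **(B2)** The complex $W_b'\xrightarrow{\zeta}\cdots\xrightarrow{\zeta}W_0'$ is homotopy equivalent to a shift of $W_0\otimes T$.

**Lemma 2.4.** *Multiplication by $\prod_ig(x_i)$ identifies $W_0$ with the kernel of $\zeta\colon W_b'\to W'_{b-1}$. For $\Gamma\in\mathcal B(c_1,c_2)$, the cohomology of $\Gamma\otimes T$ is naturally $\Gamma$, placed in degree $0$. The functor $H^0$ identifies homotopy classes of maps $\Gamma\otimes T\to\Gamma'\otimes T$ with $\mathrm{Hom}(\Gamma,\Gamma')$.*

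*Proof.* The kernel consists of the elements supported on points with all $x_i\in\mathbf F$. Dividing alternating polynomials by the Vandermonde determinant identifies $\Lambda^b_S(S[y]/fg)$ with $W_b'$, and $\Lambda^b_S(S[y]/f)$ with $W_0$. The map $g\colon S[y]/f\to S[y]/fg$ is split injective over $S$. So the image of its exterior power is a summand, which lies in the kernel and has the same rank. This proves the first claim.

The case $b=\min(c_1,c_2)$ gives $H^0(T)=S$. The top cohomologies of $T$ and $T^{-1}$ have nonzero tensor products by Nakayama's lemma. They are therefore inverse bimodules, hence projective on each side, and the Künneth formula shows that $T$ has no other cohomology. The remaining claims follow because $\Gamma$ is free as a right module and $T$ is invertible. ∎

### 2.3. Webs and foams

We use the equivariant foam category of Robert–Wagner [RW] over $\Bbbk=\mathrm{Sym}(\Sigma)$, where $|\Sigma|=N$. The following facts are standard; see [RW, QR, ETW], [Wa2, §2] and [Wa1, §2.4].

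- Morphism spaces are free $\Bbbk$-modules. The alphabet $Z$ of any edge satisfies $\chi_Z\mid\chi_\Sigma$.
- There is a monoidal 2-functor from singular Bott–Samelson bimodules to foams, taking Rickard complexes to crossings. Reidemeister moves, fork slides and fork twists hold up to homotopy and shift.
- Up to shift, a crossing with an $N$-colored edge is a single web, independent of the sign of the crossing.
- A *tag* is a vertex with edges colored $k,N-k,N$. Attaching a tag to an endpoint is an equivalence of categories. Tags slide through crossings, so one may reverse a strand while replacing its color $k$ by $N-k$.

Fix $c_1,c_2,c_3\ge b\geq 1$ with $c_1+c_2+c_3=N+b$. Let $\mathcal F(c_1,c_2,c_3)$ be the foam category with right boundary $(c_1,c_2,c_3)$ and left boundary $(b,N)$. Call the third right alphabet $\mathbf H$, and put $h=\chi_{\mathbf H}$. Define
$$\Psi\colon\mathcal B(c_1,c_2)\to\mathcal F(c_1,c_2,c_3)$$
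by adding a bottom strand and merging it with the lower left endpoint. This amounts to attaching a tag. We allow $\mathrm{Sym}(\mathbf H)$ as scalars for bimodule maps, and extend $\Psi$ linearly. If $\sigma_1,\sigma_2$ are the positive crossings on the right boundary, then $\Psi(\Gamma\otimes T)=\Psi(\Gamma)\otimes\sigma_1$ up to shift.

**Lemma 2.5.**

1. *The relation $\chi_X\mid h$ holds on $\Psi V_r$.*
2. *Images of bimodule maps span $\mathrm{Hom}(\Psi\Gamma,\Psi\Gamma')$ over $\Bbbk$.*
3. *Up to shift, $\mathrm{Hom}(\Psi W_b,\Psi\Gamma)\cong\Gamma\otimes\mathrm{Sym}(\Sigma-\mathbf F-\mathbf G)$, naturally in $\Gamma$.*

*Proof.* Let $\mathbf A$ be the lower left alphabet of $V_r$. Then $\mathbf H-X=\Sigma-(\mathbf A+X)$, and $\mathbf A+X$ is the alphabet of an edge. This proves 1.

For 2 and 3 we may remove the tag. Adjunction and (B1) reduce 2 to spaces $\mathrm{Hom}(\mathrm{Id},\rho^\vee\rho)$, where $\rho$ is a rung that thins the thinner strand and $\rho^\vee$ is its reflection. Adjunction identifies this space with $\mathrm{Hom}(\mathrm{Id},\rho\rho^\vee)$. Induction on the thinner color thus reduces 2 to endomorphisms of identity webs, which are generated by dots.

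The web $W_b$ is a merge followed by a split. By adjunction, the space in 3 is the space of maps from one strand of color $c_1+c_2$ to $\Gamma$ with its endpoints merged on both sides. The latter is a sum of such strands, indexed by a basis of $\Gamma$ over $\mathrm{Sym}(\mathbf F+\mathbf G)$. The strand has endomorphism ring $\mathrm{Sym}(\mathbf F+\mathbf G,\ \Sigma-\mathbf F-\mathbf G)$. ∎

## 3. Construction of $\mathscr C$

### 3.1. The shape of $\mathscr C$

For $m,n\ge0$, let $\gamma(m,n)$ be the directed graph with *left* vertices $1,\dots,m$, *right* vertices $m+1,\dots,m+n$, and four kinds of edges.

- *Left arcs* are $i\to m+1-i$, for $1\le i\le m/2$.
- *Right arcs* are $m+i\to m+n+1-i$, for $1\le i\le n/2$.
- *Bridges* are $m+1-i\to m+i$, for $1\le i\le\min(m,n)$.
- The vertices on no bridge form an interval $[\alpha,\beta]$. *Middle arcs* are $\beta+1-i\to\alpha-1+i$, for $1\le i\le|m-n|/2$.

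Left and right arcs are called *side arcs*. For example, $\gamma(2,5)$ is
$$6\leftarrow4\leftarrow1\to2\to3\to7\to5,$$
the zigzag of the introduction.

Reversing the order and all arrows turns $\gamma(n,m)$ into $\gamma(m,n)$. To compare $\gamma(m,n)$ with $\gamma(m+n,n)$, identify their right vertices in order. For a vertex $\alpha$ of $\gamma(m,n)$, define a left vertex of $\gamma(m+n,n)$ by
$$\hat\alpha=m+1-\alpha\quad(\alpha\text{ left}),\qquad\hat\alpha=2m+n+1-\alpha\quad(\alpha\text{ right}).$$
The edges of $\gamma(m+n,n)$ are then the following:

- the bridges $\hat\alpha\to\alpha$, for $\alpha$ right;
- the right arcs of $\gamma(m,n)$;
- an edge $\hat e\colon\hat\alpha\to\hat\beta$ for every other edge $e\colon\alpha\to\beta$. It is a middle arc if $e$ is a left arc, and a left arc otherwise.

So contracting the bridges recovers $\gamma(m,n)$. Every vertex has valence at most two, and the Euclidean algorithm shows that $\gamma(m,n)$ is a path when $m,n$ are coprime. We now assume that they are.

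Consider states with $b$ particles. A *move* $(e,\lambda)$ along $e\colon\alpha\to\beta$ takes $\lambda$ to $\lambda'=\lambda-\alpha+\beta$. Two particles moving along two different edges span a *square*. We regard functions on moves as 1-cochains.

**Lemma 3.1.** *A cochain that is closed on every square is a coboundary. There are signs $\epsilon(e,\lambda)$ with product $-1$ around every square, and they are unique up to a coboundary.*

*Proof.* Every state can be pushed to the state with all particles at the start of the path. Any two different first steps in that direction span a square. By induction, the sum of a closed cochain does not depend on the steps chosen.

Order the edges along the path, and let $\phi_e(\lambda)$ count the particles that precede $e$ on it. A move along $e$ changes only $\phi_e$, so $\epsilon(e,\lambda)=\prod_{e'<e}(-1)^{\phi_{e'}(\lambda)}$ works. ∎

### 3.2. The objects of $\mathscr C$

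If $\lambda$ has $r$ left particles, set
$$W(\lambda)=P(\lambda)\otimes_{\mathrm{Sym}(X,Y)}W_r\ \subseteq\ V_r .$$
This is the web $W_r$ with the edges $X$ and $Y$ split into the blocks of $\lambda$. It is a direct summand of $V_r$.

Choose a function $\mathrm{ht}$ on vertices that increases by $1$ along each edge, and extend it additively to states. For a move along $e\colon\alpha\to\beta$, let $\lambda^\circ=\lambda-\alpha$. Write $\lambda^\circ_{\le\beta}=\sum_{\eta\le\beta}\lambda^\circ_\eta$, and similarly for other inequalities. Define
$$\kappa(e,\lambda)=\begin{cases}\lambda^\circ_{\le\beta}-\lambda^\circ_{\le\alpha}&e\text{ a bridge},\\ b-1+\lambda^\circ_{\le\beta}-\lambda^\circ_{\le\alpha}&e\text{ a middle arc},\\ b-1+\lambda^\circ_{\ge\beta}-\lambda^\circ_{\ge\alpha}&e\text{ a side arc}.\end{cases}$$

This cochain is closed. If both or neither of $e,e'$ are side arcs, their endpoints are distinct and unlinked, so neither move affects $\kappa$ on the other. If only $e'\colon\alpha'\to\beta'$ is a side arc, each move changes $\kappa$ on the other by
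$$[\beta'\le\beta]-[\alpha'\le\beta]-[\beta'\le\alpha]+[\alpha'\le\alpha].$$

Let $w(e)$ be $c_2,\,2c_1,\,2c_2,\,2c_3$ for bridges, left arcs, middle arcs and right arcs respectively. By Lemma 3.1 there is a function $\mathrm{gr}$ on states, unique up to a constant, with
$$\mathrm{gr}(\lambda)-\mathrm{gr}(\lambda')=w(e)-2\kappa(e,\lambda).$$
With $W(\lambda)$ graded as a submodule of $V_r$, set
$$\mathscr C(m,n)=\bigoplus_{|\lambda|=b}t^{\mathrm{ht}(\lambda)}q^{\mathrm{gr}(\lambda)}\,\Psi W(\lambda).$$

### 3.3. The differential of $\mathscr C$

Let $f_r(y)$ be the Euclidean quotient of $f(y)$ by $\prod_{i>r}(x_i-y)$, and let $h_r(y)$ be that of $h(y)$ by $\prod_{i\le r}(x_i-y)$. In the notation of Lemma 2.2,
$$(f_r)_{x_r}=f_{r-1},\quad f_r(x_r)=0\text{ on }V_{r-1},\qquad(h_{r-1})_{x_r}=h_r,\quad h_{r-1}(x_r)=0\text{ on }\Psi V_r.\tag{2}$$

For a move along $e\colon\alpha\to\beta$, define $d_e\colon W(\lambda)\to W(\lambda')$ by the table below. For side arcs, $i$ is the first slot of block $\alpha$ in $\lambda$ and $j$ is the first slot of block $\beta$ in $\lambda'$. For the other edges, $i$ and $j$ are the last slots of these blocks.

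| edge | $d_e$ | description |
|---|---|---|
| bridge | $\partial_{j\leftarrow r}\ v\ \partial_{r\leftarrow i}$ | $O^+_\alpha$ on the left list, then $I^-_\beta$ on the right list |
| left arc | $\partial_{j\leftarrow r}\ f_r(x_r)\,s_{r\leftarrow1}\ \partial_{1\leftarrow i}$ | $A^{f_r}$ on the left list |
| right arc | $\partial_{j\leftarrow b}\ h_r(x_b)\,s_{b\leftarrow r+1}\ \partial_{r+1\leftarrow i}$ | $A^{h_r}$ on the right list |
| middle arc | $\partial_{j\leftarrow1}\ u\ \partial_{b\leftarrow i}$ | $B^g$ on the whole list |

In the last row, a factor $v$ is understood where the strand passes from the left list to the right list. We set $d_e=0$ if $\lambda_\alpha=0$. The degree of $d_e$ is $w(e)-2\kappa(e,\lambda)$. The differential of $\mathscr C(m,n)$ is
$$d=\sum_e\epsilon(e,\lambda)\,\Psi(d_e).$$

*Example 3.2.* Take $\gamma(2,5)$ and $b=2$, and write states as multisets. The square with initial state $12$ and final state $23$ expresses the identity $v\,\partial_1f(x_2)s_1=f_1(x_1)\,v$.

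For any left vertex $\alpha$ and right vertex $\beta$, call the maps
$$I^-_\beta(y)O^+_\alpha(y)\qquad\text{and}\qquad I^-_\alpha(y)\,g(y)\,O^+_\beta(y)$$
*transfers*. Each factor is computed in its own list. The first map has the form $\partial_{j\leftarrow r}v\,\partial_{r\leftarrow i}$, and the second has the form $\partial_{j\leftarrow1}u\,\partial_{b\leftarrow i}$.

**Proposition 3.3.** *After applying $\Psi$, side arcs commute with all transfers, and the maps $d_e$ commute and square to zero. The identities that involve no right arc hold already for bimodules. In particular, $d^2=0$.*

*Proof.* Apply (1) to a side arc and a transfer. By (2), the error term vanishes and $\varphi_y$ is the weight of the arc on the other side of the transfer. That weight is symmetric in the variables of the opposite list, so it commutes with the other half of the transfer. This proves the first claim.

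A bridge is a transfer. A middle arc is a composite of two transfers through an auxiliary empty vertex, placed last on the right or first on the left. So side arcs commute with bridges and middle arcs. A left arc and a right arc commute because each has weight symmetric in the variables on which the other acts.

Lemma 2.2 handles two arcs of the same kind. The same computation, using only parts 1 and 2 of Lemma 2.1, handles two bridges. Finally, as an operator on polynomials a bridge is $\partial_{j\leftarrow i}$. The moving strand of a middle arc crosses all the slots $i,\dots,j$ consecutively, so the two operators commute by the braid relations.

Hence the terms of $d^2$ that lie on a square cancel in pairs. If $e\neq e'$ do not span a square starting at $\lambda$, one of the two composites meets an empty block, so both vanish. ∎

## 4. Main theorem

**Theorem 4.1.** *For all $c_1,c_2,c_3\ge b$ with sum $N+b$, and all coprime $m,n\ge0$, the following hold up to overall shifts.*

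1. *$\mathscr C(m,n)$ is minimal.*
2. *$\mathscr C(m,n)\otimes\sigma_1\simeq\mathscr C(m+n,n)$ over $\mathcal F(c_2,c_1,c_3)$.*
3. *$\mathscr C(m,n)\otimes\sigma_2^{-1}\simeq\mathscr C(m,m+n)$ over $\mathcal F(c_1,c_3,c_2)$.*

### 4.1. Minimality

*Proof of property 1.* We adapt [Wa1, §5.1]. By (B1) and Lemma 2.5, maps between the $\Psi W_r$ have nonnegative degree, and those of degree zero are multiples of identities. Matrices whose entries all have positive degree therefore form an ideal $\mathfrak r$. This ideal is nilpotent in the degree-zero endomorphism ring of any finite sum of shifted webs $\Psi W_r$.

Decompose $V_r$ using a basis of $\mathbf Z[x_1,\dots,x_b]$ over $\mathrm{Sym}(X,Y)$. The maps $u$ and $v$ change $r$, so they lie in $\mathfrak r$. Elements of positive degree in $\mathrm{Sym}(X,Y,\mathbf F,\mathbf H)$ act diagonally, so they lie in $\mathfrak r$ too. Modulo these elements,
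$$f_r(x_r)\equiv\pm x_r^{\,c_1-b+r}\equiv0,$$
because $c_1\ge b$ and $\chi_X(x_r)=0$. Likewise $h_r(x_b)\equiv0$. Thus $d\in\mathfrak r$. A chain map homotopic to the identity is then unipotent, so every self homotopy equivalence is invertible. ∎

### 4.2. The first twist

Fix a state $\lambda$ of $\gamma(m,n)$ with $r$ left particles and $p=b-r$ right particles. The states of $\gamma(m+n,n)$ that contract to $\lambda$ are indexed by tuples $0\le\nu_\alpha\le\lambda_\alpha$, with $\alpha$ running over right vertices. The state $\lambda^\nu$ has $\nu_\alpha$ particles at $\hat\alpha$ and $\lambda_\alpha-\nu_\alpha$ at $\alpha$. Define a complex over $\mathcal B(c_2,c_1)$ by
$$Q(\lambda)=\bigoplus_\nu t^{\,p-|\nu|}\,W'(\lambda^\nu),\qquad\delta=\sum_\alpha(-1)^{\nu_{<\alpha}}d_{\hat\alpha\to\alpha}.$$
For each edge $e$ of $\gamma(m,n)$, define $D_e\colon Q(\lambda)\to Q(\lambda')$ to be $d_e$ if $e$ is a right arc, and $(-1)^{\kappa(\hat e,\,\cdot\,)}d_{\hat e}$ otherwise.

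These signs have product $-1$ around squares spanned by two bridges. Their product is $+1$ around all other squares, for three reasons:

- $\kappa$ is closed;
- a right arc changes neither $\nu$ nor any $\kappa(\hat e,\cdot)$;
- $\kappa(\hat\alpha\to\alpha,\lambda^\nu)=\nu_{<\alpha}+\sum_{\eta\le\alpha,\ \eta\text{ right}}(\lambda_\eta-\nu_\eta)$, and no $\hat e$ changes the last sum.

By Lemma 3.1, $\mathscr C(m+n,n)$ is therefore isomorphic to the total complex of a bicomplex, whose columns are sums of the $\Psi Q(\lambda)$ and whose horizontal differential is $\sum_e\epsilon(e,\lambda)\Psi D_e$. We identify the columns first and the horizontal maps next. Lemmas 4.2 and 4.3 do not use coprimality.

Let $P\subseteq\mathbf Z[Y]$ be the ring of polynomials symmetric in the right blocks of $\lambda$. Let $K_i\subseteq V'_{r+i}$ consist of the elements symmetric in each block $\hat\alpha$ with $\alpha$ left, in $x_{r+1},\dots,x_{r+i}$, and in $x_{r+i+1},\dots,x_b$. The complex
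$$K=\big(K_p\xrightarrow{\zeta}\cdots\xrightarrow{\zeta}K_0\big)$$
is the complex of (B2), with $p$ in place of $b$, tensored on the left with rungs carrying $x_1,\dots,x_r$. Hence, up to shift,
$$P\otimes_{\mathrm{Sym}(Y)}K\simeq W(\lambda)\otimes T.\tag{3}$$
If $\alpha_1\ge\dots\ge\alpha_i$ lists $\nu$ with multiplicity, define an operator on $P$ by
$$\theta_\nu=O^+_{\alpha_i}(x_{r+i})\cdots O^+_{\alpha_1}(x_{r+1}).$$
Here the extracted variables receive the indicated names, and the remaining variables are named $x_{r+i+1},\dots,x_b$.

**Lemma 4.2.** *The map $\Theta\colon P\otimes_{\mathrm{Sym}(Y)}K\to Q(\lambda)$ given by*
$$\phi\otimes\psi\longmapsto\big(\theta_\nu(\phi)\,\psi\big)_{|\nu|=i}\qquad(\psi\in K_i)$$
*is an isomorphism of complexes.*

*Proof.* Let $|\nu|=i-1$ and $y=x_{r+i}$. The bridge $\hat\alpha\to\alpha$ first moves a strand past $\nu_{<\alpha}$ strands of the left list. This step commutes with multiplication by $\psi$. Applying Lemma 2.1(1) once for each crossing gives
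$$(-1)^{\nu_{<\alpha}}\,O^+_{\hat\alpha}(y)\,\theta_{\nu+\alpha}=O^+_\alpha(y)\,\theta_\nu .$$
The signs arise because $\theta$ reverses the order of the extracted variables. So the $\nu$-component of $\delta\Theta(\phi\otimes\psi)$ is
$$\sum_\alpha I^-_\alpha(y)\,\psi\,O^+_\alpha(y)\,\theta_\nu(\phi).$$
Write $\psi$ as a polynomial in $y$ with coefficients symmetric in $x_{r+i},\dots,x_b$. By Lemma 2.3, the sum equals $\zeta(\psi)\,\theta_\nu(\phi)$. Thus $\Theta$ is a chain map.

Up to renaming variables, the $\theta_\nu$ with $|\nu|=i$ are the operators $\partial_w$, for $w$ a minimal representative of a double coset in
$$(\mathfrak S_{p-i}\times\mathfrak S_i)\backslash\mathfrak S_p/\textstyle\prod_{\alpha\text{ right}}\mathfrak S_{\lambda_\alpha}.$$
The ring $P$ has a $\mathrm{Sym}(Y)$-basis of Schubert polynomials $\mathrm{Sch}_{w'w}$. Here $w'$ runs over the minimal representatives of $\mathfrak S_{p-i}\times\mathfrak S_i$ modulo $\prod_\alpha\mathfrak S_{\lambda_\alpha-\nu_\alpha}\times\prod_\alpha\mathfrak S_{\nu_\alpha}$, and lengths add in $w'w$.

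We have $\partial_w\mathrm{Sch}_{w'w}=\mathrm{Sch}_{w'}$, and these polynomials form a basis of $W'(\lambda^\nu)$ over $K_i$. For another minimal representative $\tilde w$, the polynomial $\partial_{\tilde w}\mathrm{Sch}_{w'w}$ vanishes unless $\tilde w\le w'w$ in the Bruhat order, which forces $\tilde w\le w$. So $\Theta$ is unitriangular. ∎

Let $\omega$ reverse $x_1,\dots,x_b$. The operator $\iota_\lambda=\omega u^p$ reverses $X$ and $Y$ separately and multiplies by $\prod_{y\in Y}g(y)$. For $|\nu|=p$, the operator $\theta_\nu$ just reverses $Y$. By Lemmas 2.4 and 4.2,
$$\iota_\lambda\colon W(\lambda)\xrightarrow{\ \cong\ }H^0(Q(\lambda)),$$
and $Q(\lambda)$ has no other cohomology. By (3) and Lemma 2.4, $\iota_\lambda$ is induced by a homotopy equivalence $W(\lambda)\otimes T\simeq Q(\lambda)$, which we now fix.

**Lemma 4.3.** *If $e$ is not a right arc, then $D_e\,\iota_\lambda=\iota_{\lambda'}\,d_e$.*

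*Proof.* Reorder the vertices of $\gamma(m,n)$ by putting the right list in front of the left list. In degree $0$, the operator $\omega D_e\omega$ is $A^f$ for this list if $e$ is a left arc, and $B^g$ otherwise. Indeed, the sign $(-1)^\kappa$ cancels the signs produced by $\omega$.

Each factor of $u^p$ is a transfer to a new first vertex of the left list. So Proposition 3.3 settles the case of a left arc.

For $0\le k\le b$ we have $u^k\partial_i=\partial_{i+k}u^k$, with indices modulo $b$, whenever $i+k\not\equiv0$. This gives the following identities of operators on polynomials:
$$\begin{aligned}u^{p+1}\,\partial_{j\leftarrow i}&=\partial_{j-r+1\leftarrow1}\,u\,\partial_{b\leftarrow i+p}\,u^p&&(i\le r\le j),\\u^p\,\partial_{j\leftarrow1}\,u\,\partial_{b\leftarrow i}&=\partial_{j+p\leftarrow1}\,u\,\partial_{b\leftarrow i+p}\,u^p&&(j\le i\le r),\\u^p\,\partial_{j\leftarrow1}\,u\,\partial_{b\leftarrow i}&=\partial_{j-r\leftarrow1}\,u\,\partial_{b\leftarrow i-r}\,u^p&&(r<j\le i).\end{aligned}$$
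These are the claims for a bridge, a middle arc on the left, and a middle arc on the right. ∎

For a right arc, $D_e$ becomes a chain map only after applying $\Psi$. We therefore replace it by a lift.

**Lemma 4.4.** *If $e$ is a right arc, there is a chain map $\tilde D_e\colon Q(\lambda)\to Q(\lambda')$ with $\tilde D_e\,\iota_\lambda=\iota_{\lambda'}\,d_e$ and $\Psi\tilde D_e=\Psi D_e$.*

*Proof.* Let $A^{h_r}$ act on $P\otimes_{\mathrm{Sym}(Y)}K$ through $P$, with the coefficients of $h_r$ acting on $K$. Then $\tilde D_e=\Theta A^{h_r}\Theta^{-1}$ is a chain map with the first property. Applying (1) once for each factor of $\theta_\nu$ gives
$$\theta_\nu A^{h_r}=A^{h_{r+i}}\theta_\nu+\sum_{k=r+1}^{r+i}h_{k-1}(x_k)\,\Xi_k\qquad(|\nu|=i),$$
with each $\Xi_k$ in the nil-Hecke algebra of $Y$. The operator $A^{h_{r+i}}$ commutes with multiplication by $\psi\in K_i$, so the first term contributes $D_e\Theta$. Each $\phi\otimes\psi\mapsto\Xi_k(\phi)\psi$ is a bimodule map to $V'_{r+i}$, and each $h_{k-1}(x_k)$ vanishes on $\Psi V'_{r+i}$ by Lemma 2.5. ∎

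*Proof of property 2.* By Lemmas 2.4, 4.3 and 4.4, our equivalences carry $\Psi D_e$ to $\Psi(d_e)\otimes\mathrm{Id}_{\sigma_1}$ up to homotopy. The identities used are homogeneous, so the $q$-shifts agree up to a constant.

Tensor the bicomplex with $\sigma_1^{-1}$. Each $\Psi Q(\lambda)\otimes\sigma_1^{-1}$ is equivalent to $\Psi W(\lambda)$ in a single vertical degree, the same for all $\lambda$. In the homological perturbation lemma, the term that advances $k$ columns has vertical degree $1-k$, so only $k=1$ survives. That term is $\sum_e\epsilon(e,\lambda)\Psi(d_e)$. Hence $\mathscr C(m+n,n)\otimes\sigma_1^{-1}\simeq\mathscr C(m,n)$. ∎

### 4.3. The second twist

Define a contravariant functor $\Psi'\colon\mathcal B(c_3,c_2)\to\mathcal F(c_1,c_2,c_3)$ as follows. Reflect webs from top to bottom, and replace bimodule maps by their adjoints [Wa1, §2.4]. Add a top strand of color $c_1$, merge it with the adjacent left endpoint, and cross the resulting $N$-colored edge with the edge of color $b$.

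Adjoints turn positive Rickard complexes into negative ones, so $\Psi'(\Gamma\otimes T)\cong\Psi'(\Gamma)\otimes\sigma_2^{-1}$ up to shift. Lemma 2.5(1) also holds for $\Psi'$, with the alphabet of the added strand. These are the only properties of $\Psi$ used in sections 3.3 and 4.2. So $\Psi'$ yields complexes $\mathscr C'$ with
$$\mathscr C'(n,m)\otimes\sigma_2^{-1}\simeq\mathscr C'(n+m,m).$$
It remains to identify $\mathscr C'(n,m)$ with $\mathscr C(m,n)$.

**Lemma 4.5.** *There are isomorphisms $\Psi'V_{b-r}\cong\Psi V_r$ under which $\Psi'$ sends $x_i,\ \partial_i,\ s_i,\ v,\ z$ to $x_{b+1-i},\ -\partial_{b-i},\ -s_{b-i},\ v,\ z$.*

*Proof.* Consider the web from $(c_1,c_2,c_3)$ to $(b-r,N,r)$ in which the top strand sheds $Y$, the bottom strand sheds $X$, and the rest merges. By the square switch relation, $\Psi W_r$ is obtained from it by carrying $X$ across the $N$-colored edge and merging with $Y$. The other terms of that relation contain a color larger than $N$.

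Likewise, $\Psi'W_{b-r}$ is obtained by carrying $Y$ across, merging, and carrying the merged edge back. A fork slide and a Reidemeister II move give $\Psi'W_{b-r}\cong\Psi W_r$, linearly over $\mathrm{Sym}(X,Y)$.

The nil-Hecke algebra acting on $V_r$ is a matrix algebra over $\mathrm{Sym}(X,Y)$. So this isomorphism extends to one that matches the $x_i$ and $\partial_i$ as stated. The formula for $s_i=1-(x_i-x_{i+1})\partial_i$ follows by contravariance.

Now let $\xi\colon\Psi V_r\to\Psi V_{r-1}$ commute with all $x_i$ and have degree at most $c_2$. It is determined by the composites
$$\Psi W_r\hookrightarrow\Psi V_r\xrightarrow{\ \phi\,\xi\ }\Psi V_{r-1}\to\Psi W_{r-1},$$
where the last map is the longest divided difference and $\phi$ is a polynomial. The symmetric polynomials acting on $W_r$ and on $W_{r-1}$ together generate the invariants of $\mathfrak S_{r-1}\times\mathfrak S_1\times\mathfrak S_{b-r}$. So we need only let $\phi$ run over a homogeneous basis over these invariants.

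For the unique basis element of top degree, the composite has degree $\deg\xi-b+1$, and it is $\pm\zeta$ when $\xi=v$. The other composites have smaller degree. By (B1) and Lemma 2.5(2), it follows that $\xi\in\mathbf Zv$. The same argument applies to $z$.

The maps $\Psi'v$ and $\Psi'z$ commute with the $x_i$, and their degrees sum to $2c_2$. Their composite on $\Psi V_r$ is $g(x_r)$, which is nonzero by Lemma 2.5(3). Hence both have degree $c_2$, and they equal $\pm v$ and $\pm z$ with the same sign. Changing the signs of the isomorphisms, one $r$ at a time, finishes the proof. ∎

*Proof of property 3.* Let $\pi_\lambda\colon V_r\to W(\lambda)$ be the product of the longest divided differences of the blocks. It is split surjective. By Lemma 4.5, $\Psi'$ turns the inclusion of the summand for the reversed state into $\pi_\lambda$.

Let $e$ be an edge of $\gamma(m,n)$. The functor $\Psi'$ reads the word of the corresponding edge of $\gamma(n,m)$ backwards and reflects it. Up to sign, the result is a word $d^\circ_e$ that differs from $d_e$ in one respect: the moving strand crosses its whole source block and none of its target block.

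Both $\pi_\lambda$ and $\pi_{\lambda'}$ factor into $\pi_{\lambda^\circ}$ and the crossing of one strand with the rest of its block. Since $\pi_{\lambda^\circ}$ slides through the remainder of the word, we get $\pi_{\lambda'}d_e^\circ=d_e\pi_\lambda$.

The sign counts the letters $\partial_i$ and $s_i$. It is $(-1)^\kappa$ for a bridge and $(-1)^{\kappa+b-1}$ for an arc. This is a closed cochain, so Lemma 3.1 removes it. Thus $\mathscr C'(n,m)\cong\mathscr C(m,n)$ up to shift. ∎

### 4.4. Proof of Theorem 1.1

Using tags, make one endpoint of $\tau$ outgoing of color $b$, and make the other three incoming. Their colors are $b,k,N-k$ in some order, with $b\le k\le N-b$. This places the complex of $\tau$ in a category $\mathcal F(c_1,c_2,c_3)$.

The two crossingless tangles are $\Psi W_0=\mathscr C(0,1)$ with $c_1=b$, and $\Psi W_b=\mathscr C(1,0)$ with $c_3=b$. Give them slopes $0/1$ and $1/0$. Choose the sign of the slope so that $\sigma_1$ and $\sigma_2^{-1}$ send $m/n$ to $(m+n)/n$ and $m/(m+n)$.

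By Conway's classification and the Euclidean algorithm, these twists produce every rational tangle of nonnegative slope. The remaining tangles are their mirror images, whose complexes are the duals. So Theorem 4.1 gives part 1 and minimality. The rank of $P(\lambda)$ over $\mathrm{Sym}(X,Y)$ is a product of two multinomial coefficients, and for fixed $r$ these ranks sum to $m^rn^{b-r}$.

The graph $\gamma(k,1)$ has no right arcs, so sections 3.3, 4.1 and 4.2 apply to it without $\Psi$. They give a minimal complex of bimodules equivalent to $W_0\otimes T^{\otimes k}$, for any $c_1,c_2\geq b$. By [Wa1, Theorem 5.1 and Lemma 5.7], a shift of $\mathscr F^k(\mathscr P)$ is another such complex. Homotopy equivalent minimal complexes are isomorphic. ∎

## 5. Two-bridge links

### 5.1. The closure of $\mathscr C$

Let $L$ be as in Theorem 1.2. By Schubert's classification, it is obtained by closing a tangle of slope $m/n$, with $0\le m<n$, by the tangle of slope $1/0$. Either component may be taken to contain the distinguished endpoint. So we may assume that $c_3=b$ and $c_1+c_2=N$, with $c_1,c_2\ge b$.

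Up to shift, the equivariant complex of $L$ is then $\mathrm{Hom}(\Psi W_b,\mathscr C(m,n))$. By Lemma 2.5(3), this is the complex of modules
$$M=\bigoplus_\lambda W(\lambda),\qquad\Sigma=\mathbf F+\mathbf G,\qquad\mathbf H=X+Y .$$
In particular $h_r(x_b)=0$, so the right arcs act by zero.

Deleting the right arcs from $\gamma(m,n)$ leaves the following components:

- $\lfloor m/2\rfloor$ components made of a left arc and two bridges;
- $\lfloor(n-m)/2\rfloor$ middle arcs, all on the right list;
- an isolated right vertex, if $n-m$ is odd;
- a lone bridge, if $m$ is odd.

Therefore $M=\bigoplus_\mu M_\mu$, where $\mu$ runs over the distributions of $b$ particles among these components.

There are $k=\lfloor(n-1)/2\rfloor$ components containing an arc. Give them alphabets $U_1,\dots,U_k$ of the sizes prescribed by $\mu$, with union $U$. Give the isolated vertex and the lone bridge alphabets $Z$ and $Z'$, taken to be empty if the component is absent. Put
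$$R_\mu=\mathrm{Sym}(U_1,\dots,U_k,\ Z,\ Z',\ \mathbf F-U-Z,\ \mathbf G-U-Z').$$
Let $\lambda_\mu$ place the particles of each component at the head of its arc, or at its first vertex if it has no arc. Let $r=r(\mu)$ be the number of left particles of $\lambda_\mu$.

**Theorem 5.1.** *Up to a shift independent of $\mu$, the complex $M_\mu$ is a free resolution of the $S$-module*
$$t^{\mathrm{ht}(\lambda_\mu)}\,q^{\mathrm{gr}(\lambda_\mu)+r(2c_1-c_2-2b+2r)}\,R_\mu .$$

We first treat a single family of nested arcs.

**Lemma 5.2.** *On a list $1,\dots,\ell$, consider the operators $B^\varphi_{\ell+1-i\to i}$ for $i\le\ell/2$. Fix the number of particles on each arc, and on the central vertex if there is one. Let $\varphi$ be generic and monic, of degree at least the total number of particles.*

*Take cohomology one arc at a time, starting with the outermost. At each step, cohomology occurs only when all particles of that arc are at its head. The final result is $P(\lambda)/(\chi_U\mid\varphi)$, where $\lambda$ is the final state and $U$ is the union of the blocks at the heads.*

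*Proof.* Let $U_1$ be the union of the first and last blocks. The outermost arc treats all other variables as scalars. Its term with $j$ particles at the head is
$$\Lambda^j_{\mathrm{Sym}(U_1)}\big(\mathrm{Sym}(U_1)[y]/\chi_{U_1}\big),$$
and its differential is $\pm\varphi\wedge-$. This is the Koszul complex of the regular sequence generating $(\chi_{U_1}\mid\varphi)$.

On its cohomology the last block is empty, and the strand of any other arc crosses $U_1$ just after multiplication by $\varphi$. Iterating the rule $\partial_1\varphi(x_1)=\varphi(x_1)\partial_1+\partial_1(\varphi(x_1))\,s_1$ gives, for $j=|U_1|$,
$$\partial_{j+1\leftarrow1}\,\varphi(x_1)\equiv(\varphi/\chi_{U_1})(x_{j+1})\,s_{j+1\leftarrow1}\quad\bmod(\chi_{U_1}\mid\varphi).$$
So the remaining arcs act as $B^{\varphi/\chi_{U_1}}$ on the shorter list. The polynomial $\varphi/\chi_{U_1}$ is again generic of sufficient degree, and induction applies. ∎

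*Proof of Theorem 5.1.* Throughout $M_\mu$, the components containing bridges carry the variables $X=\{x_1,\dots,x_r\}$, and the others carry $Y$. We take cohomology in three stages.

*Bridges.* Regard $Y$ as scalars, and write $f=\chi_Y\bar f$, so that $\bar f$ is generic of degree $c_1-b+r\ge r$. The bridges and left arcs form $\gamma(m,m)$, which is the twist of $\gamma(0,m)$. So the bridges form complexes $Q(\lambda)$, with $(r,g,\bar f)$ in place of $(b,f,g)$.

By section 4.2, their cohomology lies in the lowest degree. It is $P(\lambda)/(\chi_X\mid g)$, embedded by reversing $X$ and multiplying by $\prod_{x\in X}\bar f(x)$. These cycles are supported on the points that send $X$ into $\mathbf G$.

*Left arcs.* By Lemma 4.3, the left arcs act on this cohomology as nested operators $\pm B^{\bar f}$. By Lemma 5.2, taking cohomology imposes the relation that the union of their alphabets lies in $\mathbf F-Y$.

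*Middle arcs.* A middle arc acts by
$$\partial_{j\leftarrow r+1}\,v\,\partial_{r+1\leftarrow1}\,u\,\partial_{b\leftarrow i}.$$
Apply it to a cycle from the first stage. After $u$, the result is supported where $x_1\in\mathbf F$ and $x_2,\dots,x_{r+1}\in\mathbf G$. The map $v$ restricts to points with $x_{r+1}\in\mathbf F$. So only the term of $\partial_{r+1\leftarrow1}$ that uses every transposition contributes, and its coefficient is $1/\chi_X(x_{r+1})$.

The middle arcs therefore act as $B^{g/\chi_X}$ on the variables $Y$ alone. By Lemma 5.2, taking cohomology imposes the relation that the union of their alphabets lies in $\mathbf G-X$.

Each stage is concentrated in one degree, so the final result is the cohomology of $M_\mu$. It is $R_\mu$, generated by $\prod_{x\in X}\bar f(x)\in W(\lambda_\mu)$. The element $1\in V_r$ has degree $-rc_2$ plus a constant, which gives the stated shift. ∎

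### 5.2. Proof of Theorem 1.2

The strand from the distinguished endpoint ends at the first, second or third right endpoint according as $(m,n)\equiv(0,1),(1,1)$ or $(1,0)$ modulo $2$. So $L$ is a knot exactly when $n$ is odd. In that case, either $m$ is even, $c_1=b$ and $Z'=\emptyset$, or $m$ is odd, $c_2=b$ and $Z=\emptyset$.

*Part 1.* We describe $\mathscr R_N(L)$ as in [Wa2]. Twisting by a character identifies it with the space of unitary representations in which the meridians are involutions with $(-1)$-eigenspaces of the prescribed dimensions. The quotient of the link group by the squares of the meridians is dihedral of order $2n$, generated by the two bridge meridians.

This group has $k$ irreducible representations of dimension two. It has two characters if $n$ is odd and four if $n$ is even. The admissible multiplicities are precisely the sizes of the alphabets in the rings $R_\mu$: the $|U_i|$ for the two-dimensional representations, and the last four sizes for the characters. For a knot, two of these four alphabets are empty.

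Hence $\mathscr R_N(L)=\bigsqcup_\mu\mathrm U(N)/J_\mu$, where $J_\mu$ is the product of the corresponding unitary groups and each $\mathrm U(|U_i|)$ is embedded diagonally twice. Since $\Sigma=\mathbf F+\mathbf G$, we have $R_\mu=H^*(\mathrm BJ_\mu)$ as a $\Bbbk$-module. Theorem 5.1 now gives the equivariant statement.

The nonequivariant homology is $H^*(M\otimes_\Bbbk\mathbf Z)=\bigoplus_\mu\mathrm{Tor}^\Bbbk(R_\mu,\mathbf Z)$. For a subgroup $J\subseteq\mathrm U(N)$ isomorphic to a product of unitary groups, the theorem of Gugenheim–May [GM] gives an additive isomorphism
$$\mathrm{Tor}^{H^*(\mathrm{BU}(N))}(H^*(\mathrm BJ),\mathbf Z)\cong H^*(\mathrm U(N)/J;\mathbf Z).$$
It is used in the same way in [Wa2, Wa3]. This proves part 1.

*Part 2.* Suppose $m$ is even; the other case exchanges $\mathbf F$ and $\mathbf G$. With the basepoint on the edge $\mathbf F$, the reduced complex is $M\otimes_S\mathbf Z$. Here $\mathbf F=U+Z$, so
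$$R_\mu=\mathrm{Sym}(U_1,\dots,U_k,Z,\mathbf G)/(\chi_U\mid g),$$
and its Koszul resolution is free over $S$.

After tensoring with $\mathbf Z$, we have $g=y^{N-b}$ and $\chi_U\chi_Z=y^b$. Since $b\le N-b$, the Koszul differential vanishes. So $\mathrm{Tor}^S(R_\mu,\mathbf Z)$ is free, with Poincaré polynomial
$$\binom{b}{|U_1|,\dots,|U_k|,\,b-|U|}_{q^2}\ \prod_{i=0}^{|U|-1}\big(1+t^{-1}q^{2(N-b-i)}\big).\tag{4}$$
At $q=t=1$, these sum to $(1+2k)^b=n^b$.

*Part 3.* Fix $b$ and put $a=q^N$. Theorem 5.1 and (4) express the reduced Poincaré polynomials for all $N\ge2b$, up to monomials, as one polynomial in $a,q,t$. The exponents of $a$ and $t$ in the shift of Theorem 5.1 are linear in $\mu$, with coefficients independent of $b$. So at $q=1$ this polynomial is
$$\Big(w_0+(1+a^2t^{-1})\sum_{i=1}^kw_i\Big)^b,$$
where the $w_i$ are monomials in $a,t$ independent of $b$.

Wedrich [We2, Theorem 2] proved that the reduced colored HOMFLY homology of a knot over $\mathbf C$ is finite-dimensional, and that for all large $N$ it collapses to the reduced $\mathfrak{sl}_N$ homology. After a monomial change of the variables $a,t$, the collapse is $a=q^N$. A polynomial is determined up to a monomial by these specializations, each taken up to a monomial. Hence ours is $P_b$. ∎

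*Example 5.3.* The figure-eight knot has $(m,n)=(2,5)$. For $b=2$, Theorem 5.1 and (4) give its $25$ generators:
$$\begin{aligned}P_2=1&+(1+q^2)(1+a^2q^{-4}t^{-1})(q^2t^{-1}+a^{-2}t^2)\\&+(1+a^2q^{-4}t^{-1})(1+a^2q^{-6}t^{-1})\big(q^6t^{-2}+(1+q^2)a^{-2}q^4t+a^{-4}q^4t^4\big).\end{aligned}$$
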